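\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{exmp}{Example}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\DCF}{\mathrm{DCF}_0}
\newcommand{\THr}{T_{\mathrm{Hr}}}
\newcommand{\eps}{\varepsilon}
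\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\im}{Im}

\title[The Ab Initio Construction as a Reduct of $\mathrm{DCF}_0$]{Hrushovski's Ab Initio Construction as a Reduct of a Differentially Closed Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hrushovski's uncollapsed ab initio structure is $\omega$-stable, has a regular type that is not locally modular, and interprets no infinite group.

We show that it is a reduct of a differentially closed field of characteristic $0$. Thus Zilber's trichotomy for regular types, which holds in $\DCF$, fails in its reducts. More generally, the uncollapsed ab initio structure for any finite language and rational weights is definable in a model of $\DCF$. Its theory also has a complex analytic model, interpretable in a dense pair of o-minimal structures. The predimension inequality comes from compact quaternionic Shimura varieties.
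\end{abstract}

\maketitle

\section*{Introduction}
Zilber's trichotomy predicts that a geometry arising in a stable structure is locally modular unless it comes from a field. Hrushovski \cite{Hr} refuted this by amalgamating finite hypergraphs. The simplest form of his example, the uncollapsed ab initio structure, is an $\omega$-stable $3$-hypergraph which interprets no infinite group, although its generic type is regular and not locally modular.

In structures of geometric origin the trichotomy has held up well. Hrushovski and Sokolovi\'c proved it for minimal types in $\DCF$ (see \cite{PZ}). It follows for all regular types of $\DCF$, since a type of infinite rank is non-orthogonal to the generic type of the field (compare \cite{MPS}). The trichotomy also tends to pass to \emph{relics}, that is, to structures interpretable in the given one. By work of Castle \cite{Cas} and Castle, Hasson and Ye \cite{CHY}, every relic of an algebraically closed field is one-based or interprets the field.

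These results on relics concern finite rank, and leave open whether the trichotomy for regular types passes to relics of $\DCF$. The question is tied to Zilber's hypothesis that structures built by Hrushovski's method have prototypes in complex geometry \cite{Zil,TZ}. Several amalgams have been realized in this spirit. Liouville functions give a model of the theory of generic curves \cite{Koi}, and Tent and Zilber \cite{TZ} obtain a non-desarguesian plane analytically. The amalgams attached to the differential equations of $\exp$ and $j$ are reducts of $\DCF$ \cite{Kir09,Asl,AEK}, but they contain the field. As for the ab initio structure, Evans \cite{Ev} showed that it is a reduct of a trivial stable structure, which is itself an amalgam. To our knowledge, it had not been interpreted in a differentially closed field or in a tame expansion of the real field.

We give both interpretations. Let $L$ be a finite relational language. Give each $R\in L$, of arity $n_R\geq1$, a rational weight $\alpha_R\in(0,1]$, and let $q$ be a common denominator of the weights. The corresponding ab initio theory $T_\alpha$ is the theory of the \emph{rich} $L$-structures (see \S\ref{S:abinitio}).

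\begin{maintheorem}\label{T:dcf}
There is a countable field $k_0$ such that every $K\models\DCF$ whose constants contain $k_0$ defines, over $k_0$, a rich $L$-structure with universe $K^q$. If $K$ is countable, this structure is the generic model of $T_\alpha$.
\end{maintheorem}

For one ternary relation of weight $1$ we have $q=1$. So Hrushovski's structure is a reduct of a differentially closed field with some constants named, and the question above has a negative answer (Corollary~\ref{C:trichotomy}). Our second result provides the analytic prototype. Here $\SL_2$ acts by M\"obius transformations and $[u]$ is the orbit of $u$.

\begin{maintheorem}\label{T:analytic}
There are a countable algebraically closed field $k\subset\CC$ and locally closed complex submanifolds $\Sigma_R\subset\CC^{1+qn_R}$ of codimension $q\alpha_R$ such that, for every $t\in\CC\setminus k$, the relations
$$\{([u_1],\dots,[u_{qn_R}])\mid (g_0t,g_1u_1,\dots,g_{qn_R}u_{qn_R})\in\Sigma_R\text{ for some }g_i\in\SL_2(k)\}$$
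make $((\CC\setminus k)/\SL_2(k))^q$ a rich $L$-structure. It is interpretable in a dense pair of o-minimal fields. Moreover, every dense pair of models of $\mathrm{Th}(\RR_{\mathrm{an}})$ interprets a model of $T_\alpha$.
\end{maintheorem}

The manifolds $\Sigma_R$ uniformize subvarieties of compact Shimura varieties, chosen so that the only atypical relations come from Hecke correspondences. These correspondences disappear on passing to M\"obius orbits. What remains of the Ax--Schanuel inequality is then exactly Hrushovski's inequality $\delta\geq0$.

Ax--Schanuel for Shimura varieties is due to Mok, Pila and Tsimerman \cite{MPT}. We prove the version we need directly, by the method of Ax \cite{Ax} as developed for flat connections in \cite{BCFN}. Our existence arguments adapt those of \cite{Kir09,AEK} and Kirby's blurring \cite{Kir19}. The link between $\delta$ and Hall's marriage theorem was exploited by Evans \cite{Ev}. The orbits $[u]$ are imaginaries of the kind described by Pillay \cite{Pil} in pairs of algebraically closed fields. In that setting, Zhu \cite{Zhu} controls dependence between orbits by a subgroup of the product of the acting groups, and corrects transcendence degree by the dimension of the group. We use counterparts of both devices.

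Section~1 recalls the ab initio structures and constructs the varieties. Section~2 proves the transcendence inequality. Section~3 turns it into a predimension and gives a criterion for richness, which Section~4 verifies in differential fields and in dense pairs.

\section{Preliminaries}
\subsection{Ab Initio Structures}\label{S:abinitio}
Fix $L$, $\alpha$ and $q$ as above. Either of the two usual conventions may be used throughout. In the \emph{ordered} one, a relation $R$ is an arbitrary set of $n_R$-tuples. In the \emph{symmetric} one, it is a set of $n_R$-element subsets. We call these tuples or subsets the \textbf{instances} of $R$. The relations we construct, including those in Theorem~\ref{T:analytic}, are ordered. In the symmetric convention, each is to be replaced by the set of $n_R$-element subsets having some enumeration in the relation.

For a finite $L$-structure $A$ with $r_R(A)$ instances of $R$, put
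$$\delta(A):=|A|-\sum_{R\in L}\alpha_R\,r_R(A).$$
Let $\mathcal K$ be the class of finite structures all of whose substructures have $\delta\geq0$. For finite $A\subset M$, write $A\leq M$ if $\delta(A)\leq\delta(D)$ for all finite $D$ with $A\subset D\subset M$.

A structure $M$ is \textbf{rich} if its finite substructures lie in $\mathcal K$ and, whenever $A\leq M$ and $A\leq B\in\mathcal K$, there is an embedding $h:B\to M$ over $A$ with $h(B)\leq M$.

\begin{fact}[\cite{Hr,BS}; see also \cite{Ev,EF}]\label{F:abinitio}
\leavevmode
\begin{enumerate}
\item The relation $\leq$ is transitive.
\item All rich structures have the same theory $T_\alpha$. Up to isomorphism, there is exactly one countable rich structure, the \textbf{generic model}.
\item Let $\THr$ be the theory $T_\alpha$ for one symmetric ternary relation of weight $1$. It is $\omega$-stable of U-rank $\omega$. Its generic type is regular, with a flat geometry that is not locally modular, and it interprets no infinite group.
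\end{enumerate}
\end{fact}

We will need one auxiliary relation which is not part of the language. A \textbf{colour} is an element $\tau$ of $L\sqcup\{\circ\}$. Put
$$m_R:=qn_R,\qquad c_R:=q\alpha_R,\qquad m_\circ:=c_\circ:=1,\qquad d_\tau:=m_\tau+1.$$
These are integers, and $1\leq c_\tau\leq m_\tau$. All objects in the next two subsections are chosen once for each colour. We omit the subscript $\tau$ when we can.

\subsection{Quaternionic Shimura Varieties}
We refer to \cite[Chapters 14 and 38]{Voi} for the facts used here. Choose a totally real number field $F$ of degree $d$, two rational primes $p\neq p'$ that split completely in $F$, and primes $\mathfrak p\mid p$ and $\mathfrak p'\mid p'$ of $F$. Let $\cB$ be the quaternion algebra over $F$ ramified exactly at $\mathfrak p$ and $\mathfrak p'$. It is a division algebra. We use different rational primes for different colours, so the rings $\cB_\tau$ are pairwise non-isomorphic.

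The real embeddings of $F$ extend to embeddings $\sigma_0,\dots,\sigma_m:\cB\to M_2(\RR)$, each of whose images spans $M_2(\RR)$. Through them, the group
$$\cB^+:=\{b\in\cB\mid\det\sigma_i(b)>0\text{ for all }i\}$$
acts on $\HH^d$, where $\HH$ is the upper half-plane. The coordinates on $\HH^d$ are $z_0,\dots,z_m$.

Let $\Gamma$ be a torsion-free subgroup of finite index in the group of norm one units of a maximal order of $\cB$. It acts freely and properly discontinuously on $\HH^d$. Since $\cB$ is a division algebra, $X:=\Gamma\backslash\HH^d$ is compact, and it is projective by Kodaira's theorem. Let $\pi:\HH^d\to X$ be the quotient map.

Every $b\in\cB^+$ commensurates $\Gamma$. So $X_b:=(\Gamma\cap b^{-1}\Gamma b)\backslash\HH^d$ is projective, and $z\mapsto z$ and $z\mapsto bz$ induce finite coverings $p_1,p_2:X_b\to X$. The \textbf{Hecke correspondence} $T_b$ is the closed subvariety $(p_1,p_2)(X_b)$ of $X\times X$.

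\subsection{Flat Connections}\label{S:connections}
For each $i$, the representation $\sigma_i$ defines a flat bundle $\Gamma\backslash(\HH^d\times\CC^2)$ on $X$ with trivial determinant. The vector $(z_i,1)$ spans a line subbundle. By GAGA, the bundle, its connection and the subbundle are algebraic.

On a suitable dense affine open set $X^0\subset X$, choose for each $i$ an algebraic basis of determinant $1$ whose first vector lies in the subbundle. Written as columns, it is a meromorphic map $\Phi_i$ from $\HH^d$ to $\SL_2(\CC)$, holomorphic on $\pi^{-1}(X^0)$, with
\begin{equation}\label{eq:Phi}
\Phi_i(\gamma z)=\sigma_i(\gamma)\Phi_i(z),\qquad \Phi_i(z)\infty=z_i,\qquad \Phi_i^{-1}d\Phi_i=\pi^*\eta_i
\end{equation}
for $\gamma\in\Gamma$. Here the connection matrix $\eta_i$ is a regular $\fsl_2$-valued $1$-form on $X^0$, and $d\eta_i+\eta_i\wedge\eta_i=0$. Let $\omega_i$ and $\varphi_i$ be the lower left entries of $\eta_i$ and $\Phi_i$. Then $\varphi_i$ has no zeros on $\pi^{-1}(X^0)$, and
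\begin{equation}\label{eq:omega}
\pi^*\omega_i=-\varphi_i^2\,dz_i.
\end{equation}
In particular, $\omega_0,\dots,\omega_m$ form a basis of each cotangent space of $X^0$.

Fix a smooth irreducible locally closed subvariety $S\subset X^0$ of codimension $c$ such that
\begin{equation}\label{eq:general}
\text{any $d-c$ of the $\omega_i$ restrict to a basis of each cotangent space of $S$.}
\end{equation}
To find one, take a general subspace of codimension $c$ in a tangent space $T_xX^0$. Take $c$ regular functions that vanish at $x$ and whose differentials cut out this subspace, and let $S$ be a small Zariski neighbourhood of $x$ in their zero set. Note that $\dim S\geq1$.

For $b\in\cB^+$, let $b_i\in\SL_2(\RR)$ be the positive multiple of $\sigma_i(b)$ of determinant $1$, and put $N_{b,i}(z):=\Phi_i(z)^{-1}b_i^{-1}\Phi_i(bz)$. By \eqref{eq:Phi}, this matrix fixes $\infty$ and is invariant under $\Gamma\cap b^{-1}\Gamma b$. It is therefore a rational map $X_b\dashrightarrow\SL_2$, regular on $p_1^{-1}(X^0)\cap p_2^{-1}(X^0)$, and
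\begin{equation}\label{eq:gauge}
p_2^*\eta_i=N_{b,i}^{-1}(p_1^*\eta_i)N_{b,i}+N_{b,i}^{-1}dN_{b,i}.
\end{equation}

Let $k_0\subset\CC$ be a countable algebraically closed field which contains the entries of all $\sigma_i(b)$, and over which all of these countably many varieties, algebraic maps and forms are defined.

\subsection{Notation}
In Sections 2 and 3, $K$ is an algebraically closed field and $\Delta$ is a set of derivations of $K$. Their common field of constants $C$ is then algebraically closed, and we assume $k_0\subset C$.
\begin{itemize}
\item For $u\in\PP^1(K)$, we write $[u]$ for the orbit $\SL_2(C)u$. The set $\PP^1(C)$ is a single orbit, denoted by $*$. The set of all other orbits is $O:=(K\setminus C)/\SL_2(C)$.
\item For $s\in X^0(K)$ and a form $\eta$ on $X^0$ over $k_0$, we write $\eta(s)$ for its pullback to $\Omega_{K/C}$. For $\partial\in\Delta$, we write $\iota_\partial$ for contraction, and $\eta(\partial s):=\iota_\partial\eta(s)$.
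\item Points $s,s'\in X(K)$ are \textbf{related} if $(s,s')\in T_b(K)$ for some $b\in\cB^+$. Points of different colours are never related.
\end{itemize}
Complex points are related exactly when their lifts lie in one $\cB^+$-orbit. Since finitely generated extensions of $k_0$ embed in $\CC$ over $k_0$, being related is an equivalence relation for every $K$. Related points are interalgebraic over $k_0$.

\section{Algebraic Relations between Frames}
We now attach orbits to points of $X^0(K)$ by solving linear differential equations, and bound the transcendence degree of the solutions from below.

\begin{defi}
A \textbf{frame} at $s\in X^0(K)$ is a tuple $Y=(Y_0,\dots,Y_m)\in\SL_2(K)^d$ such that $\partial Y_i=Y_i\,\eta_i(\partial s)$ for all $i$ and all $\partial\in\Delta$.
\end{defi}

If $s$ has a frame $Y$, then its frames are exactly the $gY$ with $g\in\SL_2(C)^d$. So the orbits $[Y_i\infty]$ depend only on $s$.

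\begin{lemma}\label{L:hecke}
If $s,s'\in X^0(K)$ are related and have frames $Y,Y'$, then $[Y_i\infty]=[Y_i'\infty]$ for all $i$.
\end{lemma}
\begin{proof}
Take $x\in X_b(K)$ with $p_1(x)=s$ and $p_2(x)=s'$. By \eqref{eq:gauge}, the tuple $(Y_iN_{b,i}(x))_i$ is a frame at $s'$, and $N_{b,i}(x)$ fixes $\infty$.
\end{proof}

\begin{thm}\label{T:AS}
Let $r\geq1$, and let $s_j\in X^0_{\tau_j}(K)\setminus X^0_{\tau_j}(C)$, for $1\leq j\leq r$, be pairwise unrelated points with frames $Y^j$. Then
$$\trdeg\big(C(s_1,Y^1,\dots,s_r,Y^r)/C\big)\geq1+3\sum_jd_{\tau_j}.$$
\end{thm}

The next two lemmas explain why no special subvarieties other than the $T_b$ appear in this statement.

\begin{lemma}\label{L:algebra}
Every proper $\QQ$-subalgebra of $\cB$ is commutative, and every ring automorphism of $\cB$ is inner.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be a non-commutative $\QQ$-subalgebra. It is a division algebra, with centre $F_0$ say. Proper $F$-subalgebras of $\cB$ are commutative, so $F\mathcal D=\cB$, and hence $F_0\subset F$. The surjection $\mathcal D\otimes_{F_0}F\to\cB$ is an isomorphism, because its source is simple. As $p$ splits completely, there are $[F:F_0]$ primes of $F$ above $\mathfrak p\cap F_0$, all of local degree one. So $\cB$ ramifies at all of them or at none. But $\mathfrak p$ is the only ramified prime above $p$. Thus $F_0=F$ and $\mathcal D=\cB$.

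A ring automorphism of $\cB$ induces an automorphism of $F$ preserving $\{\mathfrak p,\mathfrak p'\}$, and so fixing $\mathfrak p$. The primes above $p$ correspond to the embeddings $F\to\QQ_p$, on which $\mathrm{Aut}(F)$ acts freely. So the automorphism is $F$-linear, and it is inner by the Skolem--Noether theorem.
\end{proof}

Let $Z$ be a connected complex projective manifold with universal cover $\tilde Z$ and deck group $\Lambda$. A holomorphic map $s:Z\to X$ lifts to $f=(f_0,\dots,f_m):\tilde Z\to\HH^d$. Its \textbf{monodromy} is the homomorphism $\rho:\Lambda\to\Gamma$ with $f(\xi x)=\rho(\xi)f(x)$.

\begin{lemma}\label{L:rigid}
Let $s:Z\to X_\tau$ and $s':Z\to X_{\tau'}$ be non-constant holomorphic maps, with lifts $f,f'$ and monodromies $\rho,\rho'$.
\begin{enumerate}
\item The group $\rho(\Lambda)$ spans $\cB_\tau$ over $\QQ$. Hence, for every $i$, the group $\sigma_i\rho(\Lambda)$ has no fixed point in $\PP^1(\CC)$, and $f_i$ is non-constant.
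\item If $\sigma_i\rho$ and $\sigma_{i'}\rho'$ are conjugate under $\SL_2(\CC)$, then $\tau=\tau'$, $i=i'$, and $f=bf'$ for some $b\in\cB^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{L:algebra}, it is enough to show that $\rho(\Lambda)$ is not abelian. Suppose it is, and fix $i$. An element $\gamma\neq1$ of $\Gamma$ generates a quadratic field extension of $F$, so $\sigma_i(\gamma)$ has distinct eigenvalues. Hence $\sigma_i\rho(\Lambda)$ fixes two distinct points of $\PP^1(\CC)$ which are either complex conjugate or both real.

In the first case, there is a M\"obius map $w$ from $\HH$ to the unit disc in which the group acts by rotations, so $|w\circ f_i|$ is $\Lambda$-invariant. In the second case, there is a M\"obius map $w:\HH\to\HH$ in which it acts by positive dilations, so $\arg(w\circ f_i)$ is $\Lambda$-invariant. The invariant function attains its maximum, as $Z$ is compact. By the open mapping theorem, $f_i$ is constant. This holds for every $i$, contradicting that $s$ is non-constant.

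It follows that $\sigma_i\rho(\Lambda)$ spans $M_2(\CC)$ and has no fixed point. The value of a constant $f_i$ would be such a point.

(2) By (1), the conjugation induces a ring isomorphism $\phi:\cB_{\tau'}\to\cB_\tau$ such that $\phi\rho'=\rho$ and $\sigma_i\phi$ is conjugate to $\sigma_{i'}$. So $\tau=\tau'$, and $\phi$ is conjugation by some $b\in\cB^\times$. Then $\sigma_i$ and $\sigma_{i'}$ agree on $F$, so $i=i'$.

Fix any index $l$ and put $g:=\sigma_l(b)f'_l:\tilde Z\to\CC\setminus\RR$. Both $g$ and $f_l$ are equivariant for $\sigma_l\rho$. For $(z,w)\in\HH\times(\CC\setminus\RR)$, let $w^-$ be whichever of $w,\bar w$ lies in the lower half-plane, and set
$$\psi(z,w):=\log\frac{|z-w^-|^2}{yv},\qquad\text{where }y=\im z,\quad v=|\im w|.$$
This is a smooth $\SL_2(\RR)$-invariant function. Its Levi matrix has diagonal entries $1/(4y^2)$ and $1/(4v^2)$. The off-diagonal entries vanish if $w\notin\HH$. If $w\in\HH$, they have modulus $|z-\bar w|^{-2}=(|z-w|^2+4yv)^{-1}$. So $\psi$ is plurisubharmonic, and strictly so where $z\neq w$.

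The function $\psi(f_l,g)$ descends to a plurisubharmonic function on $Z$, and is therefore constant. If $f_l\neq g$, then by (1) there is a point where $f_l$ and $g$ differ and $df_l\neq0$. The Levi form of $\psi(f_l,g)$ is non-zero there, a contradiction. Hence $f_l=\sigma_l(b)f'_l$ for all $l$. In particular each $\sigma_l(b)$ preserves $\HH$, so $b\in\cB^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:AS}]
Let $K_1$ be the field in the statement, let $n:=\sum_jd_{\tau_j}$, and let $\fg:=\fsl_2(C)^n$, with factors indexed by the pairs $(i,j)$. Define $\theta\in\fg\otimes_C\Omega_{K_1/C}$ by
$$\theta_{ij}:=\big(dY^j_i-Y_i^j\eta_i(s_j)\big)(Y_i^j)^{-1}.$$
We regard $K\otimes_{K_1}\Omega_{K_1/C}$ as a subspace of $\Omega_{K/C}$. It has dimension $\trdeg(K_1/C)$. Flatness of $\eta_i$ gives $d\theta=\theta\wedge\theta$, and the frame equations say that $\iota_\partial\theta=0$ for $\partial\in\Delta$. So $\theta$ is killed by the Lie derivatives $\mathcal L_\partial=\iota_\partial d+d\iota_\partial$.

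Write $\theta=\sum_ae_a\otimes\theta^a$, where both the $e_a\in\fg$ and the $\theta^a\in\Omega_{K_1/C}$ are linearly independent over $C$. Let $\fh$ be the span of the $e_a$. The $\theta^a$ are even independent over $K$. Otherwise, take a shortest relation $\sum x_a\theta^a=0$, with some $x_a=1$. Applying $\mathcal L_\partial$ gives the shorter relation $\sum(\partial x_a)\theta^a=0$. So all $x_a$ lie in $C$, which is impossible.

Since $s_1$ is not a $C$-point, some $\iota_\partial$ is non-zero on $K\otimes_{K_1}\Omega_{K_1/C}$. Its kernel contains the $\theta^a$, so
$$\dim\fh\leq\trdeg(K_1/C)-1.$$
It remains to show that $\fh=\fg$. The forms $\theta^a\wedge\theta^{a'}$ with $a<a'$ are linearly independent, and
$$\sum_{a<a'}[e_a,e_{a'}]\otimes\theta^a\wedge\theta^{a'}=d\theta=\sum_ae_a\otimes d\theta^a.$$
Hence $\fh$ is a Lie subalgebra.

We claim that $\fh$ projects onto every product of two factors of $\fg$. Let $Z_0$ be the locus of $(s_j,Y^j)_j$ over $C$. We view the $s_j$ and $Y^j$ as maps on $Z_0$, and $\theta$ as a rational $\fh$-valued form on $Z_0$. The maps $s_j$ are non-constant, and no $(s_{j'},s_j)$ with $j\neq j'$ sends $Z_0$ into a Hecke correspondence. Only these facts will be used. The data are defined over a countable algebraically closed field between $k_0$ and $C$. Embedding it in $\CC$ over $k_0$, we may assume that $Z_0$ and $\fh$ are complex.

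Let $Z$ be a projective manifold birational to $Z_0$ on which the $s_j$ are morphisms, with lifts $f^j$ and monodromies $\rho_j$. Let $Z'\subset\tilde Z$ be the preimage of a dense Zariski open set on which the $Y^j$ are regular and the $s_j$ land in $X^0_{\tau_j}$. It is connected. By \eqref{eq:Phi}, the holomorphic maps $G_{ij}:=Y_i^j\,\Phi_i(f^j)^{-1}$ on $Z'$ satisfy
$$dG_{ij}\,G_{ij}^{-1}=\theta_{ij},\qquad G_{ij}(\xi x)=G_{ij}(x)\,\sigma_i\rho_j(\xi)^{-1}.$$
Let $H\subset\SL_2(\CC)^n$ be any closed subgroup whose Lie algebra contains $\fh$. The first equation shows that $G=(G_{ij})$ takes values in a single coset $HG(x_0)$. The second then shows that the image of $(\sigma_i\rho_j)_{i,j}$ lies in $G(x_0)^{-1}HG(x_0)$.

If $\fh$ does not project onto the factor $(i,j)$, its image there lies in a Borel subalgebra. Then $\sigma_i\rho_j(\Lambda)$ has a fixed point, contrary to Lemma~\ref{L:rigid}(1). So $\fh$ projects onto each factor. Suppose it does not project onto the product of the factors $(i,j)\neq(i',j')$. By Goursat's lemma, its image is the graph of an automorphism of $\fsl_2$, which is inner. Then $\sigma_i\rho_j$ and $\sigma_{i'}\rho_{j'}$ are conjugate. By Lemma~\ref{L:rigid}(2), we have $i=i'$, so $j\neq j'$, and $(s_{j'},s_j)$ sends $Z$ into some $T_b$. This contradiction proves the claim.

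Finally, fix one factor of $\fg$. For each other factor, the kernel of the projection of $\fh$ to it is an ideal of $\fh$ which maps onto the fixed factor. The iterated bracket of these ideals lies in the fixed factor. It is all of it, since $\fsl_2$ is perfect. Hence $\fh=\fg$.
\end{proof}

\section{Predimension and Richness}
Fix $t\in K\setminus C$. In this section we define an $L$-structure on $O^q$, and reduce its richness to the solvability of systems with as many equations as unknowns.

\begin{defi}
An \textbf{edge} of colour $\tau$ is a point $s\in S_\tau(K)$ having a frame $Y$ with $Y_0\infty=t$. Its \textbf{cost} is $c_\tau$, and its tuple of \textbf{vertices} is
$$v(s):=([Y_1\infty],\dots,[Y_{m_\tau}\infty])\in(O\cup\{*\})^{m_\tau}.$$
For a set $\cS$ of edges, let $M(\cS)$ be the following $L$-structure on $O^q$. The relation $R(a_1,\dots,a_{n_R})$ holds if the concatenation $a_1\cdots a_{n_R}$ equals $v(s)$ for some $s\in\cS$ of colour $R$.
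\end{defi}

An edge is never a $C$-point, since otherwise $Y_0$ and $t$ would be constant. By Lemma~\ref{L:hecke}, related edges have the same vertices.

Fix $\cS$ and put $M:=M(\cS)$. For finite $V\subset O$, let $E(V)$ be the set of classes, modulo being related, of edges in $\cS$ with all vertices in $V\cup\{*\}$. Define
$$\eps(V):=|V|-\sum_{e\in E(V)}\mathrm{cost}(e).$$

\begin{prop}\label{P:eps}
The set $E(V)$ is finite, and $\eps(V)\geq0$.
\end{prop}
\begin{proof}
Let $s_1,\dots,s_r$ represent distinct classes in $E(V)$, where $r\geq1$, and let $\tau_j$ be their colours. Pick a representative of each orbit in $V$, and represent $*$ by $\infty$. We can choose frames $Y^j$ such that $Y^j_0\infty=t$ and every other $Y_i^j\infty$ is one of these representatives.

Together with $t$, the representatives generate a field of transcendence degree at most $1+|V|$ over $C$. Over this field, each $Y_i^j$ lies in a coset of the two-dimensional stabilizer of $\infty$, and each $s_j$ lies in $S_{\tau_j}$. So Theorem~\ref{T:AS} gives
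$$1+3\sum_jd_{\tau_j}\leq1+|V|+\sum_j\big(2d_{\tau_j}+(d_{\tau_j}-c_{\tau_j})\big),$$
that is, $\sum_jc_{\tau_j}\leq|V|$.
\end{proof}

Call a finite set $V\subset O$ \textbf{closed} if $\eps(V)\leq\eps(V')$ for all finite $V'\supset V$. Since $\eps$ takes values in $\mathbb N$, every finite set lies in a closed one.

\begin{lemma}\label{L:strong}
Every finite substructure of $M$ lies in $\mathcal K$. If $V$ is closed, then $V^q\leq M$.
\end{lemma}
\begin{proof}
Let $D\subset M$ be finite, and let $V'$ be the set of coordinates of its elements. Then $|V'|\leq q|D|$. Each instance of $R$ in $D$ is witnessed by a class in $E(V')$ of cost $q\alpha_R$. Distinct instances have distinct witnesses, because a class determines its colour and vertices. Hence $q\delta(D)\geq\eps(V')\geq0$.

Now let $V$ be closed and $V^q\subset D$. Then $V\subset V'$ and $|V'\setminus V|\leq q|D\setminus V^q|$. An instance in $D$ that is not contained in $V^q$ is witnessed in $E(V')\setminus E(V)$. Therefore
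\[q(\delta(D)-\delta(V^q))\geq\eps(V')-\eps(V)\geq0.\qedhere\]
\end{proof}

\begin{defi}
A \textbf{square system} over a finite set $V\subset O$ consists of a finite set $W$ of variables and a finite set of \textbf{constraints}. A constraint $e$ is a pair consisting of a colour $\tau_e$ and a tuple $v_e=(v_{e,1},\dots,v_{e,m_e})$ from $V\sqcup W$. Here $m_e:=m_{\tau_e}$, and likewise $c_e:=c_{\tau_e}$. We require that there be sets $I_e\subset\{1,\dots,m_e\}$ of size $c_e$ such that $(e,i)\mapsto v_{e,i}$ is a bijection from $\bigsqcup_eI_e$ onto $W$.

A \textbf{solution} consists of a map $h:W\to O\cup\{*\}$, extended by the identity on $V$, and edges $s_e\in\cS$ of colour $\tau_e$ with $v(s_e)=h(v_e)$. It is \textbf{proper} if $h$ maps $W$ injectively into $O\setminus V$.
\end{defi}

Note that $|W|=\sum_ec_e$. Our criterion for richness is the following condition:
\begin{equation}\tag{EC}\label{eq:EC}
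\text{every square system has a proper solution.}
\end{equation}

\begin{prop}\label{P:rich}
If \eqref{eq:EC} holds, then $M$ is rich.
\end{prop}
\begin{proof}
Let $A\leq M$ and $A\leq B\in\mathcal K$. Choose a closed set $V$ with $A\subset V^q$. Put $W:=(B\setminus A)\times\{1,\dots,q\}$, and identify $b\in B\setminus A$ with $((b,1),\dots,(b,q))$. Thus $B\subset(V\sqcup W)^q$. Each instance of a relation $R$ in $B$ that is not contained in $A$ gives a constraint of colour $R$ by concatenation. In the symmetric convention, we first choose one enumeration of the instance.

Take any set $\mathcal E$ of these constraints, and let $B'$ consist of $A$ and the elements of the corresponding instances. From $\delta(B')\geq\delta(A)$ we get $\sum_{e\in\mathcal E}c_e\leq q|B'\setminus A|$. The right side is the number of variables occurring in $\mathcal E$. By Hall's marriage theorem, we can assign to each constraint $e$ a set of $c_e$ variables occurring in it, so that these sets are disjoint. Let $I_e$ consist of one position for each of them. For every unassigned variable $w$, add the constraint $(w)$ of colour $\circ$. The result is a square system over $V$.

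Take a proper solution, and put $V':=V\cup h(W)$. The edges $s_e$ represent distinct classes in $E(V')\setminus E(V)$, of total cost $|W|=|V'\setminus V|$. As $V$ is closed, there are no other classes in $E(V')\setminus E(V)$, and $\eps(V')=\eps(V)$. So $V'$ is closed as well, and $(V')^q\leq M$ by Lemma~\ref{L:strong}.

Applied coordinatewise, $h$ is an injection $B\to(V')^q$ fixing $A$, and $h(B)\cap V^q=A$. By our description of $E(V')$, the instances in $(V')^q$ are those in $V^q$ together with the images of those in $B$. Hence $h$ is an embedding. Moreover, if $h(B)\subset D\subset(V')^q$, then
$$\delta(D)-\delta(h(B))\geq\delta(D\cap V^q)-\delta(A)\geq0.$$
Thus $h(B)\leq(V')^q\leq M$, and we conclude by transitivity.
\end{proof}

When constructing solutions, we will not have to check properness directly. The predimension does it for us.

\begin{lemma}\label{L:proper}
Suppose that every square system over a closed set $V$ has a solution whose edges $s_e$ are pairwise unrelated and represent no class in $E(V)$. Then \eqref{eq:EC} holds.
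\end{lemma}
\begin{proof}
Given a square system over $V$, we may enlarge $V$ to a closed set. Take a solution as in the hypothesis, and put $V':=V\cup(h(W)\setminus\{*\})$. Then
$$0\leq\eps(V')-\eps(V)\leq|V'\setminus V|-\sum_ec_e=|V'\setminus V|-|W|.$$
So $h$ maps $W$ injectively into $O\setminus V$.
\end{proof}

The last lemma of this section says that the linearization of a square system is generically invertible. For each constraint $e$, let $H_e$ be a matrix over some fixed field, with $c_e$ rows and with columns $H_{e,0},\dots,H_{e,m_e}$. For indeterminates $x=(x_{e,i})$, let $J(x)$ be the square matrix of the linear map
\begin{equation}\label{eq:J}
(y_w)_{w\in W}\longmapsto\Big(\sum_{i\geq1,\ v_{e,i}\in W}x_{e,i}\,y_{v_{e,i}}\,H_{e,i}\Big)_e.
\end{equation}

\begin{lemma}\label{L:det}
If all $c_e\times c_e$ minors of each $H_e$ are non-zero, then $\det J(x)$ is a non-zero polynomial.
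\end{lemma}
\begin{proof}
Set $x_{e,i}=1$ for $i\in I_e$, and $x_{e,i}=0$ otherwise. Up to the order of its columns, $J$ becomes block diagonal, and the blocks are $c_e\times c_e$ submatrices of the $H_e$.
\end{proof}

The hypothesis on $H_e$ says that its kernel projects isomorphically onto every set of $m_e+1-c_e$ coordinates. This is how \eqref{eq:general} will be used.

\section{Differential Fields and Dense Pairs}
We now verify \eqref{eq:EC} in two situations. In the first we extend a derivation, and in the second we use the implicit function theorem.

\begin{proof}[Proof of Theorem~\ref{T:dcf}]
Let $(K,\partial)\models\DCF$ with $k_0\subset C$, and let $\Delta=\{\partial\}$. Take $t$ with $\partial t=1$, and let $\cS$ be the set of all edges. The Schwarzian derivative
$$\Sch(u):=\frac{\partial^3u}{\partial u}-\frac32\Big(\frac{\partial^2u}{\partial u}\Big)^2$$
maps $K\setminus C$ onto $K$, as $K$ is differentially closed. Its fibres are the $\SL_2(C)$-orbits. So it identifies $O$ with $K$, and $[t]$ with $0$. In this way $M(\cS)$ becomes a structure on $K^q$ that is definable over $k_0$.

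By Proposition~\ref{P:rich} and Fact~\ref{F:abinitio}(2), it suffices to prove \eqref{eq:EC}. This condition is expressed by a set of sentences over $k_0$, one for each shape of square system. So we may assume that $K$ is $\aleph_1$-saturated. We check the hypothesis of Lemma~\ref{L:proper}.

Consider a square system over $V$. Let $K_0\subset K$ be a countable algebraically closed differential subfield containing $k_0$, $t$, a representative $u_v$ of each $v\in V$, and an edge from each class in $E(V)$. Form an abstract field extension
$$K_1:=K_0(s_e,\ u_w,\ \lambda_{e,i},\ \mu_{e,i}),\qquad w\in W,\quad0\leq i\leq m_e,$$
in which $(s_e)_e$ is a generic point of $\prod_eS_{\tau_e}$ over $K_0$, and the other generators are algebraically independent over $K_0((s_e)_e)$. The varieties $S_\tau$ are smooth and defined over constants. So we can extend $\partial$ from $K_0$ to $K_1$ by prescribing arbitrary $K_1$-rational tangent vectors $\partial s_e\in T_{s_e}S_{\tau_e}$, and arbitrary derivatives for the other generators.

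Put $u_{e,0}:=t$ and $u_{e,i}:=u_{v_{e,i}}$ for $i\geq1$. The matrix
$$Y(u,\lambda,\mu):=\begin{pmatrix}u\lambda&u\lambda\mu-\lambda^{-1}\\ \lambda&\lambda\mu\end{pmatrix}\in\SL_2$$
sends $\infty$ to $u$. The lower left, upper left and upper right entries of the traceless matrix $Y^{-1}\partial Y$ are, respectively,
$$-\lambda^2\partial u,\qquad\lambda^2\mu\,\partial u+\frac{\partial\lambda}{\lambda},\qquad\lambda^2\mu^2\partial u+2\mu\frac{\partial\lambda}{\lambda}+\partial\mu.$$
We want $(Y(u_{e,i},\lambda_{e,i},\mu_{e,i}))_i$ to be a frame at $s_e$. The last two entries can be given any values by choosing $\partial\lambda_{e,i}$ and then $\partial\mu_{e,i}$. So we only need to arrange that
\begin{equation}\label{eq:lower}
\omega_i(\partial s_e)=-\lambda_{e,i}^2\,\partial u_{e,i}\qquad\text{for all }e\text{ and }i.
\end{equation}

The image of $T_{s_e}S_{\tau_e}$ under $(\omega_0,\dots,\omega_{m_e})$ is the kernel of a matrix $H_e$ over $k_0(s_e)$ with $c_e$ rows. By \eqref{eq:general}, all its maximal minors are non-zero. Tangent vectors satisfying \eqref{eq:lower} exist precisely when
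$$\sum_{i=0}^{m_e}\lambda_{e,i}^2\,(\partial u_{e,i})\,H_{e,i}=0\qquad\text{for all }e.$$
This is an inhomogeneous linear system in the unknowns $\partial u_w$. Its matrix is $J(x)$ from \eqref{eq:J}, with $x_{e,i}=\lambda_{e,i}^2$. The $\lambda_{e,i}$ are algebraically independent over the entries of the $H_e$, so this matrix is invertible by Lemma~\ref{L:det}. Hence the required extension of $\partial$ exists.

By saturation, the differential field $K_1$ embeds in $K$ over $K_0$. The $s_e$ become edges, and with $h(w):=[u_w]$ they form a solution. They are independent generic points over $K_0$ of varieties of positive dimension. Since related points are interalgebraic over $k_0$, the $s_e$ are pairwise unrelated, and are unrelated to every $K_0$-point. So they represent no class in $E(V)$, and Lemma~\ref{L:proper} applies.
\end{proof}

\begin{exmp}
For $\THr$, the variety $X$ is a fourfold and $S$ is a hypersurface. The relation on $K$ is the symmetrization of
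$$\exists s\in S\ \exists Y\ \Big(Y\text{ is a frame at }s\ \wedge\ \Sch(Y_0\infty)=0\ \wedge\bigwedge_{i=1}^3\Sch(Y_i\infty)=x_i\Big),$$
where each equation is understood to assert that $Y_i\infty$ is non-constant.
\end{exmp}

\begin{cor}\label{C:trichotomy}
Let $K\models\DCF$ be $\omega$-saturated. There is a definable ternary relation $R$ on $K$ such that $(K,R)$ has a regular type that is not locally modular, and its theory interprets no infinite group.
\end{cor}
\begin{proof}
The field $k_0$ embeds in the constants of $K$. Apply Theorem~\ref{T:dcf} to $\THr$, and use Fact~\ref{F:abinitio}(3).
\end{proof}

We turn to the analytic model. A \textbf{dense pair} is an o-minimal expansion of an ordered group together with a predicate for a proper dense elementary substructure.

\begin{fact}[\cite{vdD}]\label{F:dense}
The dense pairs of models of a complete o-minimal theory of ordered fields, possibly with extra structure, are all elementarily equivalent.
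\end{fact}

For each colour, choose an open box $U\subset\CC^d=\RR^{2d}$ with rational corners which meets $\pi^{-1}(S)$ and whose closure lies in $\pi^{-1}(X^0)$. Put $\Sigma:=U\cap\pi^{-1}(S)$. Let $\mathcal R$ be the real field expanded by the real and imaginary parts of the elements of $k_0$, and of the coordinates of $\pi|_U$ and $\Phi_i|_U$ for all colours. It is a reduct of $\RR_{\mathrm{an}}$ in a countable language, and so it is o-minimal. Let $P\prec\mathcal R$ be countable, and put $k:=P(\sqrt{-1})$. Then $(\mathcal R,P)$ is a dense pair, and $k$ is an algebraically closed field containing $k_0$.

The following construction is standard; compare \cite{Wil}.

\begin{lemma}\label{L:derivations}
There is a set $\Delta$ of derivations of $\CC$ with common field of constants $k$ such that $\partial(f(z))=df_z(\partial z)$ whenever $\partial\in\Delta$ and $f$ is a $P$-definable map holomorphic near $z$.
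\end{lemma}
\begin{proof}
Fix a basis of $\RR$ over $P$ for definable closure in $\mathcal R$. A tuple $\bar\beta$ of distinct basis elements lies in the interior of every $P$-definable set containing it. So $P$-definable functions are $C^1$ near $\bar\beta$, and two of them that agree at $\bar\beta$ agree near $\bar\beta$.

Given a basis element $\beta$ and $x\in\RR$, write $x=g(\bar\beta)$, where $g$ is $P$-definable and $\bar\beta$ contains $\beta$. Let $\partial_\beta x$ be the corresponding partial derivative of $g$ at $\bar\beta$. This is well defined, and satisfies the chain rule for $P$-definable $C^1$ maps. In particular, $\partial_\beta$ is a derivation vanishing on $P$. If $\partial_\beta x=0$ for all $\beta$, then the partial derivatives of $g$ vanish near $\bar\beta$. Then $g$ takes the value $x$ at a rational point, so $x\in P$.

Let $\Delta$ consist of the extensions of the $\partial_\beta$ to $\CC$. The stated formula is the real chain rule, since $df_z$ is $\CC$-linear.
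\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:analytic}]
Take $K=\CC$ with $\Delta$ as in Lemma~\ref{L:derivations}, so that $C=k$, and fix $t\in\CC\setminus k$. For $z\in\Sigma$, the lemma and \eqref{eq:Phi} show that $(\Phi_i(z))_i$ is a frame at $\pi(z)$. If moreover $z_0\in[t]$, then $\pi(z)$ is an edge with vertices $([z_1],\dots,[z_m])$. Let $\cS$ be the set of edges of this form, of all colours. Then $M(\cS)$ is the structure in the statement. Again we check the hypothesis of Lemma~\ref{L:proper}.

Consider a square system over $V$, and pick representatives $u_v\in\CC$ for $v\in V$. As before, write $u_{e,0}=t$ and $u_{e,i}=u_{v_{e,i}}$. We need complex numbers $u_w$ and matrices $g_{e,i}\in\SL_2(k)$ such that
\begin{equation}\label{eq:analytic}
(g_{e,0}u_{e,0},\dots,g_{e,m_e}u_{e,m_e})\in\Sigma_{\tau_e}\qquad\text{for all }e.
\end{equation}

We first allow $g_{e,i}\in\SL_2(\CC)$. Choose any numbers $u_w$ and any points $z^e\in\Sigma_{\tau_e}$. Near $z^e$, the manifold $\Sigma_{\tau_e}$ is the zero set of a holomorphic submersion to $\CC^{c_e}$. By \eqref{eq:omega} and \eqref{eq:general}, all maximal minors of its Jacobian matrix $H_e$ at $z^e$ are non-zero. By Lemma~\ref{L:det}, there are $x_{e,i}\in\CC^\times$ with $\det J(x)\neq0$. Let $g^0_{e,i}\in\SL_2(\CC)$ send $u_{e,i}$ to $z_i^e$ with derivative $x_{e,i}$.

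This solves \eqref{eq:analytic}, and the Jacobian matrix of the local equations with respect to the $u_w$ is $J(x)$. By the implicit function theorem, \eqref{eq:analytic} has a solution $(u_w)$ for all $(g_{e,i})$ close enough to $(g^0_{e,i})$. As $\SL_2(k)$ is dense in $\SL_2(\CC)$, we can take all $g_{e,i}$ in $\SL_2(k)$. We obtain a solution of the square system, with $h(w)=[u_w]$.

It remains to make the edges unrelated. Suppose that $\pi(z)$ and $\pi(z')$ are related, where $z_0=gt$ and $z_0'=g't$ with $g,g'\in\SL_2(k)$. Then $g't=\sigma_0(b)gt$ for some $b\in\cB^+$. All these matrices have entries in $k$, and $t$ is transcendental over $k$. So $g'$ and $\sigma_0(b)g$ are the same M\"obius transformation, and $g'\in\SL_2(\RR)g$.

Such cosets are closed and nowhere dense in $\SL_2(\CC)$. We can therefore choose the $g_{e,0}$ successively in distinct cosets, also avoiding the finitely many cosets that come from $E(V)$. Now Lemma~\ref{L:proper} and Proposition~\ref{P:rich} show that $M(\cS)$ is rich.

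The sets $\Sigma_R$ are $\emptyset$-definable in $\mathcal R$. So $M(\cS)$ is interpretable in $(\mathcal R,P)$, uniformly in $t$. For each sentence of $T_\alpha$, the assertion that it holds in $M(\cS)$ for all $t\notin k$ is a sentence about the pair. By Fact~\ref{F:dense}, it is true in every dense pair of models of $\mathrm{Th}(\mathcal R)$. Every dense pair of models of $\mathrm{Th}(\RR_{\mathrm{an}})$ has such a pair as a reduct, which proves the last statement.
\end{proof}

\begin{rmk}
Rationality of the weights cannot be dropped from Theorem~\ref{T:dcf}. For graphs with an irrational weight, the theory of the generic model is not superstable \cite{Las}, so it is not interpretable in $\DCF$. Nor can the dense pair in Theorem~\ref{T:analytic} be replaced by an o-minimal structure, since a stable theory interpretable in one has finite U-rank \cite{Gag}.

The regular type in Corollary~\ref{C:trichotomy} has rank $\omega$, and our results say nothing about the trichotomy for strongly minimal relics of $\DCF$. Finally, the universe $O$ is already interpretable in the pair of algebraically closed fields $(K,C)$, whereas our relations use a transcendental uniformization. We do not know whether this pair interprets a model of $\THr$.
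\end{rmk}

\end{document}
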